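\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbk}{\Bbbk}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\adj}{\operatorname{adj}}

\begin{document}

\title[Unirationality of general Fano threefolds]
{Unirationality of general Fano threefolds in characteristic 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
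We prove that the general member of each of the 105 families of Fano
threefolds is unirational over an algebraically closed field of
characteristic 2. The main case is the sextic double solid, which is
unirational as soon as its branch surface is smooth. It follows that
rational points on these threefolds are potentially dense over infinite
fields of characteristic 2.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a \emph{Fano threefold} over a field $\bbk$, that is, a smooth
projective threefold with ample anticanonical class. One calls $X$
\emph{unirational} if there is a dominant rational map
$\bbP^N\dashrightarrow X$ defined over $\bbk$. The problem of deciding
which Fano threefolds are unirational goes back to G.~Fano and L.~Roth.

Over $\bbC$, Fano threefolds form 105 families, and classical
constructions settle the problem for most of them (see \cite{IP}). It is
open for the general member of three families of Picard rank one: the
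quartic threefolds, the double Veronese cones and the sextic double
solids. It is therefore also open for one family of blow-ups of double
Veronese cones. B.~Segre \cite{Segre} found special smooth quartics which
are unirational. Recently A.~Massarenti \cite{Mas} constructed unirational
smooth double Veronese cones, as well as unirational singular sextic
double solids.

The least is known about smooth sextic double solids. Not one of them is
known to be unirational over $\bbC$ (see \cite{CT}). Even the potential
density of rational points over number fields, which holds in the other
two families \cite{HT,BT}, is open. The best result is due to I.~Cheltsov
and Yu.~Tschinkel \cite{CT}, who prove potential density for a subfamily of
codimension $3$ in the $68$-dimensional moduli space.

In positive characteristic the list of Fano threefolds is the same. This
was shown by H.~Tanaka, in part with M.~Asai and A.~Kanemitsu
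\cite{TanI,TanII,AT,TanIV,KT,Tan105}, after earlier work of
N.~Shepherd-Barron \cite{SB} and G.~Megyesi \cite{Meg}. Here a
parametrization may be inseparable. Such maps are a familiar source of
unirational varieties, but the usual examples, such as the Fermat surfaces
of T.~Shioda \cite{Shioda}, are special in their families. We show that in
characteristic $2$ the problem has a positive answer for the general
member of every family.

\begin{thm}\label{thm:main}
Over an algebraically closed field of characteristic $2$, the general
member of each of the $105$ families of Fano threefolds is unirational.
\end{thm}

The word \emph{general} refers to a dense Zariski open subset of the
parameter spaces listed in Section~\ref{sec:list}, so the theorem has
content over $\overline{\mathbb F}_2$ as well.

For sextic double solids the open condition is explicit, and the proof
works over perfect fields and in higher dimension. In characteristic $2$ a
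\emph{sextic double cover} of $\bbP^n$ is a hypersurface
\begin{equation}\label{eq:sds}
y^2+g(x_0,\dots,x_n)\,y+f(x_0,\dots,x_n)=0
\end{equation}
in $\bbP(1,\dots,1,3)$, where $g$ and $f$ are forms of degrees $3$ and $6$.
The cover is \'etale outside the \emph{branch cubic} $G=V(g)$.

\begin{thm}\label{thm:sds}
Let $X$ be a smooth sextic double cover of $\bbP^n$, $n\ge3$, over a
perfect field $\bbk$ of characteristic $2$. If the branch cubic is smooth
and has a $\bbk$-point, then $X$ is unirational over $\bbk$.
\end{thm}

(Over a finite field the $\bbk$-point exists by the Chevalley--Warning
theorem.) These results have the following arithmetic consequence.

\begin{corollary}\label{cor:density}
Let $X$ be a Fano threefold over an infinite field $F$ of characteristic
$2$ which is general over $\overline F$. Then $X(F')$ is Zariski dense for
some finite extension $F'/F$. This applies to every smooth sextic double
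solid with smooth branch cubic $G$, and if $G(F)\neq\emptyset$ one may take
$F'/F$ purely inseparable.
\end{corollary}

The proof of Theorem~\ref{thm:sds} uses the lines in $\bbP^n$ whose
preimage in $X$ is singular at a given ramification point $p$. These
preimages are in general curves of genus one, and their branches at $p$
are parametrized by a quadric. Cheltsov and Tschinkel use the same curves
in characteristic $0$, with $p$ moving on a curve of genus at most one in
the branch sextic. In characteristic $2$ the whole ramification divisor is
unirational, so we may let $p$ be its generic point. We then attach a
residual point to each branch. The delicate step is to show that these
points fill up $X$. It rests on the inseparability of the ramification
divisor over $G$ and on the $27$ lines of a cubic surface.

Our parametrizations use the Frobenius map. We make no claim about
separable unirationality or about characteristic $0$, and we do not treat
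all special members of the families (see Remark~\ref{rem:cone}).

Section~\ref{sec:prelims} contains two criteria for unirationality and the
classification. Section~\ref{sec:cubics} is about cubic hypersurfaces. In
Section~\ref{sec:covers} we prove Theorem~\ref{thm:sds} and treat double
Veronese cones by the same method. In Section~\ref{sec:others} we go
through the other families and prove Theorem~\ref{thm:main} and
Corollary~\ref{cor:density}.

\section{Preliminaries on unirationality}\label{sec:prelims}

From now on $\bbk$ is a perfect field of characteristic $2$, and varieties
are integral. A finitely generated extension of $\bbk$ is
\emph{unirational} if it embeds over $\bbk$ in some $\bbk(t_1,\dots,t_N)$.
We will use J.~Koll\'ar's theorem \cite{Kollar}: over any field, a smooth
cubic hypersurface of dimension at least $2$ with a rational point is
unirational.

\subsection{Conics}

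The next lemma is standard. The point on the conic comes from a subspace
on which the polar form vanishes; compare \cite[Theorem~4.4]{DD} for pairs
of quadrics.

\begin{lem}\label{lem:frob}
Let $K$ be a unirational extension of $\bbk$.
\begin{enumerate}
\item Every finite purely inseparable extension of $K$ is unirational.
\item If $E\subset\bbP^2_K$ is a conic which is regular as a scheme, then
$K(E)$ is unirational.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K\subset\bbk(t_1,\dots,t_N)$. A finite purely inseparable extension of
$K$ lies in $K^{1/q}$ for some power $q$ of $2$. As $\bbk$ is perfect,
$K^{1/q}\subset\bbk(t_1^{1/q},\dots,t_N^{1/q})$. This proves (1).

Let $E=V(Q)$. The polar form of $Q$ is alternating, so its rank is $0$ or
$2$. If the rank is $0$, then $Q$ is the square of a linear form over a
finite purely inseparable extension $K'$ of $K$. If the rank is $2$, the
radical is spanned by a vector $\omega\in K^3$. Regularity gives
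$Q(\omega)\ne0$, so $E$ is smooth. On a two-dimensional subspace containing
$\omega$ we have $Q=\alpha x^2+\beta y^2$, so $E$ has a point over
$K'=K(\sqrt\alpha,\sqrt\beta)$. In both cases
$(E_{K'})_{\mathrm{red}}\cong\bbP^1_{K'}$. Hence $K(E)\subset K'(t)$, and
(2) follows from (1).
\end{proof}

\subsection{Two criteria}

The first criterion passes from a divisor to the ambient variety.

\begin{lem}\label{lem:divisor}
Let $X$ be a variety and $p\in X$ a point of codimension $1$ whose residue
field $K$ is unirational. Let $\calO$ be the local ring of a closed point
on a smooth conic over $K$. Suppose that some $\bbk$-morphism
$\Spec\calO\to X$ sends the closed point to $p$ and the generic point to a
point other than $p$. Then $X$ is unirational.
\end{lem}

\begin{proof}
The only point other than $p$ which specializes to $p$ is the generic
point of $X$. Thus $\bbk(X)$ embeds in the fraction field of $\calO$, which
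is unirational by Lemma~\ref{lem:frob}.
\end{proof}

The second criterion builds up $X$ from a point.

\begin{lem}\label{lem:growth}
Assume that $\bbk$ is algebraically closed, and let $U$ be a dense open
subset of a smooth variety $X$. Let $\calE\to U$ be either a smooth
projective family of curves of genus $0$ or the projection
$U\times\bbP^2\to U$. Let $\varphi:\calE\dashrightarrow X$ be a rational map
whose domain meets every fiber $\calE_p$, and let $C_p$ be the closure of
$\varphi(\calE_p)$. If $p\in C_p$ and $T_pC_p=T_pX$ for all $p\in U(\bbk)$,
then $X$ is unirational.
\end{lem}

\begin{proof}
Let $Z$ be a unirational closed subvariety of $X$ which meets $U$ and has
the largest possible dimension. The variety $\calE|_{Z\cap U}$ is
unirational by Lemma~\ref{lem:frob}, and so is the closure $Z'$ of its
image. For $p\in Z\cap U$ we have $p\in C_p\subset Z'$. Hence
$Z\subset Z'$, and $Z=Z'$ by maximality. At a smooth point $p$ of $Z\cap U$
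we obtain $T_pZ\supset T_pC_p=T_pX$. Therefore $Z=X$.
\end{proof}

\subsection{The list of Fano threefolds}\label{sec:list}

Let $\bbk$ be algebraically closed. There are $17$ families of Picard rank
$\rho=1$. Besides $\bbP^3$ and the quadric, they are given by the following
models. The $V_d$ have index $2$ and degree $d$, and the $X_{2g-2}$ have
index $1$ and genus $g$.

\begin{center}
\begin{tabular}{ll}
$V_1$ & sextic in $\bbP(1,1,1,2,3)$ (double Veronese cone)\\
$V_2$ & quartic in $\bbP(1,1,1,1,2)$\\
$V_3$ & cubic in $\bbP^4$\\
$V_4$ & intersection of two quadrics in $\bbP^5$\\
$V_5$ & section of $\Gr(2,5)$ by $3$ hyperplanes\\
$X_2$ & sextic in $\bbP(1,1,1,1,3)$ (sextic double solid)\\
$X_4$ & quartic in $\bbP^4$\\
$X_6$ & intersection of a quadric and a cubic in $\bbP^5$\\
$X_8$ & intersection of three quadrics in $\bbP^6$\\
$X_{10}$ & section of $\Gr(2,5)$ by $2$ hyperplanes and a quadric\\
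$X_{12}$ & section of $\mathrm{OGr}_+(5,10)\subset\bbP^{15}$ by $7$
hyperplanes\\
$X_{14}$ & section of $\Gr(2,6)$ by $5$ hyperplanes\\
$X_{16}$ & section of $\mathrm{LGr}(3,6)\subset\bbP^{13}$ by $3$
hyperplanes\\
$X_{18}$ & section of $G_2/P_2\subset\bbP^{13}$ by $2$ hyperplanes\\
$X_{22}$ & $3$-spaces in $\bbk^7$ isotropic for three alternating forms
\end{tabular}
\end{center}

In each case the equations vary in an affine space or a Grassmannian. The
\emph{parameter space} of the family is the open subset where they define a
smooth threefold. We quote the classification in the following form.

\begin{thm}\label{thm:list}
Let $X$ be a Fano threefold over $\bbk$.
\begin{enumerate}
\item If $\rho=1$, then $X$ is $\bbP^3$, a quadric, one of the models above,
or a double cover of a quadric or of $V_5$. These double covers are special
members of the families $X_4$ and $X_{10}$
\textup{(\cite{Meg,TanI,TanII}, \cite[Theorem~1.2]{KT})}.
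\item If $\rho=2$, then $X$ is a conic bundle over $\bbP^2$ or the blow-up of
a smooth curve on $\bbP^3$, on a quadric or on some $V_d$. The threefolds
$V_1$ and $V_2$ occur only in the families 2-1 and 2-3, where the curve is
an intersection of two half-anticanonical divisors \textup{(\cite{AT})}.
\item If $\rho\ge3$, then $X$ is a conic bundle over a del Pezzo surface or
a blow-up of $\bbP^3$ \textup{(\cite[\S1.1]{TanIV})}.
\end{enumerate}
\end{thm}

A general member of 2-1 or 2-3 is thus a blow-up of a general $V_1$ or
$V_2$. In the other families with $\rho\geq2$ we will not need any
generality assumption.

\section{Asymptotic directions on cubic hypersurfaces}\label{sec:cubics}

Let $G=V(g)\subset\bbP^n$ be a smooth cubic hypersurface. In affine
coordinates centered at a point $p\in G$, write $g=g_1+g_2+g_3$ with $g_i$
homogeneous of degree $i$. The restriction of $g_2$ to $T_pG=\ker g_1$ is
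the \emph{second fundamental form} at $p$. These quadratic forms make up a
section
\[
\mathrm{II}\in H^0(G,\Sym^2\Omega_G\otimes\calO_G(3)).
\]

\begin{prop}\label{prop:asymptotic}
Let $n\ge3$. At the generic point of $G$, the form $\mathrm{II}$ does not
vanish identically on any hyperplane of the tangent space which is defined
over $\bbk(G)$.
\end{prop}

\begin{proof}
We may assume that $\bbk$ is algebraically closed. Suppose that such a
hyperplane exists. It extends to a subbundle of corank $1$ of $T_G$ over a
dense open set. A general linear section $S$ of dimension $2$ is a smooth
cubic surface meeting this open set. Intersecting the subbundle with $T_S$,
we find that the second fundamental form of $S$ has a nontrivial zero over
$\bbk(S)$. So we may assume that $G=S$ and that $\mathrm{II}$ is a product of
two rational $1$-forms.

The section $\mathrm{II}$ vanishes at $p$ exactly when the tangent plane
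section at $p$ has a triple point there. It then consists of three distinct
lines through $p$, so $\mathrm{II}$ has finitely many zeros. Write the two
factors as sections $\ell_i$ of $\Omega_S\otimes L_i$ with finitely many
zeros, for suitable line bundles $L_1,L_2$. Their product also has finitely
many zeros. Hence $L_1\otimes L_2\cong\calO_S(3)$, and we may assume
$\mathrm{II}=\ell_1\ell_2$. Put
\[
\delta=\ell_1\wedge\ell_2\in H^0(S,\omega_S(3))=H^0(S,\calO_S(2)).
\]
If $\delta=0$, then $L_1\cong L_2$, which is impossible because
$\calO_S(3)$ has odd degree on a line. Thus $V(\delta)$ is a curve of degree
$6$.

The form $\mathrm{II}$ vanishes on the tangent vectors of every line in
$S$. So for each line, one of $\ell_1,\ell_2$ vanishes on all of its tangent
vectors. Fix a line $\Lambda\subset S$. There are five planes through
$\Lambda$ which cut $S$ in three distinct lines. In each of these planes,
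two of the three lines are annihilated by the same $\ell_i$. At their common
point $p$ we get $\ell_i(p)=0$, hence $\delta(p)=0$ and $\mathrm{II}(p)=0$.
The plane is the tangent plane at $p$, so all three lines pass through $p$.
In particular $p\in\Lambda$, and different planes give different points.
Now $\delta|_\Lambda$ is a section of $\calO_\Lambda(2)$ with five zeros, so
it vanishes. Thus $V(\delta)$ contains all $27$ lines, a contradiction.
\end{proof}

\section{Double covers}\label{sec:covers}

\subsection{The residual point}

Both families in this section are handled by one computation. We
approximate a branch of a singular curve by the graph of a cubic polynomial
so closely that only one other intersection point remains.

\begin{lem}\label{lem:residual}
Let $(\calO,\frakm)$ be a discrete valuation ring of characteristic $2$. Let
\[
P(s)=P_1s+P_2s^2+P_3s^3,\qquad F(s)=F_2s^2+\dots+F_6s^6
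\]
be polynomials over $\calO$, and let $\lambda\in\calO$. Assume that
\begin{enumerate}
\item $\lambda^2+P_1\lambda+F_2=0$,
\item $P_1$ is a nonzero element of $\frakm$,
\item $P_2$ and $P_2\lambda+F_3$ are units.
\end{enumerate}
Then there are $s,y\in\frakm$ with $y^2+P(s)y+F(s)=0$ and $P(s)\ne0$.
\end{lem}

\begin{proof}
For $y=\lambda s+\mu s^2+\nu s^3$, condition (1) gives
\begin{align*}
y^2+P(s)y+F(s)={}&(P_1\mu+P_2\lambda+F_3)s^3\\
&+(P_1\nu+\mu^2+P_2\mu+P_3\lambda+F_4)s^4+As^5+Bs^6,
\end{align*}
where $A=P_2\nu+P_3\mu+F_5$ and $B=\nu^2+P_3\nu+F_6$. In the fraction field
of $\calO$ put
\[
\mu=\frac{P_2\lambda+F_3}{P_1},\qquad
\nu=\frac{\mu^2+P_2\mu+P_3\lambda+F_4}{P_1}.
\]
Let $v$ be the valuation and $m=v(P_1)>0$. By (3) we find in turn
\[
v(\mu)=-m,\quad v(\nu)=-3m,\quad v(A)=-3m,\quad v(B)=-6m.
\]
Thus $s=A/B$ gives a solution with $v(s)=3m$. For this solution
$v(y)\ge3m$ and $v(P(s))=4m$.
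\end{proof}

\subsection{Sextic double solids}

We first note that the general equation \eqref{eq:sds} satisfies the
smoothness assumptions of Theorem~\ref{thm:sds}. Fix a smooth cubic $g$. A
singular point $(x,y)$ of $X$ has $g(x)=0$, so the candidates form a variety
of dimension $n$. For each candidate, being singular prescribes the value and
the first derivatives of $f$ at $x$. These are $n+1$ independent conditions,
so $X$ is smooth for general $f$.

\begin{proof}[Proof of Theorem~\ref{thm:sds}]
We work in the chart $x_0=1$. The field $K_0=\bbk(G)$ is unirational by
Koll\'ar's theorem.

We claim that $f|_G$ is not a square in $K_0$. Otherwise, since $G$ is
normal, its square root comes from a section of $\calO_G(3)$, hence from a
cubic form $h$. Then $f=h^2+gh'$ for a cubic form $h'$, and \eqref{eq:sds}
becomes
\[
(y+h)^2+g\,(y+h')=0.
\]
This is singular along the nonempty locus $g=y+h=y+h'=0$, which proves the
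claim.

Let $\xi\in K_0^n$ be the generic point of $G$. Put $\eta=\sqrt{f(\xi)}$ and
$K=K_0(\eta)$. Then
\begin{equation}\label{eq:insep}
\eta\notin K_0,\qquad\text{and}\qquad a^2\in K_0\ \text{ for all }a\in K.
\end{equation}
The point $p=(\xi,\eta)$ has codimension $1$ in $X$. Its residue field $K$ is
unirational by Lemma~\ref{lem:frob}.

Expand
\[
g(\xi+u)=g_1(u)+g_2(u)+g_3(u),\qquad
f(\xi+u)=\eta^2+f_1(u)+\dots+f_6(u)
\]
into forms with coefficients in $K_0$. After the substitution
$(x,y)\mapsto(\xi+u,\eta+y)$, the equation of $X$ is
\begin{equation}\label{eq:local}
y^2+(g_1+g_2+g_3)\,y+\tilde f_1+\dots+\tilde f_6=0,\qquad
\tilde f_j=f_j+\eta g_j,
\end{equation}
where $g_j=0$ for $j>3$.

As $\bbk$ is perfect and $f|_G$ is not a square, its differential is nonzero.
This means that $g_1$ and $f_1$ are linearly independent. By
Proposition~\ref{prop:asymptotic}, there is a vector $u_0\in K_0^n$ with
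\[
g_1(u_0)=f_1(u_0)=0,\qquad g_2(u_0)\ne0.
\]
Choose also $u_1\in K^n$ with $g_1(u_1)=1$ and $f_1(u_1)=\eta$. For
$u=u_0+\tau u_1$ we have $\tilde f_1(u)=0$, $g_1(u)=\tau$ and
\[
\tilde f_2(u)=a\tau^2+b\tau+c,\qquad c=f_2(u_0)+\eta\,g_2(u_0),
\]
with $a,b\in K$. Since $f_2(u_0)\in K_0$ and $g_2(u_0)\in K_0^\times$, we see
from \eqref{eq:insep} that
\begin{equation}\label{eq:c}
c\notin K_0.
\end{equation}

Let $E\subset\bbP^2_K$ be the closure of the affine conic
\[
\lambda^2+\tau\lambda+a\tau^2+b\tau+c=0.
\]
The radical of its polar form is the point $(\lambda,\tau)=(b,0)$. The value
of the equation there is the half-discriminant $b^2+c$, which is nonzero by
\eqref{eq:insep} and \eqref{eq:c}. So $E$ is smooth (see
\cite[Proposition~2.2]{DD}). Let $(\calO,\frakm)$ be the local ring of $E$ at
the closed point $\tau=0$, $\lambda^2=c$.

We apply Lemma~\ref{lem:residual} with $P_j=g_j(u)$ and $F_j=\tilde f_j(u)$.
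Condition (1) is the equation of $E$, and (2) holds because $P_1=\tau$.
Modulo $\frakm$ we have $P_2\equiv g_2(u_0)\ne0$ and
\[
(P_2\lambda+F_3)^2\equiv g_2(u_0)^2\,c+\tilde f_3(u_0)^2.
\]
The second summand lies in $K_0$ and the first does not. Hence the sum is
nonzero and (3) holds.

Let $s,y\in\frakm$ be given by the lemma. By \eqref{eq:local},
$(\xi+su,\eta+y)$ is an $\calO$-point of $X$. It sends the closed point to
$p$. It does not send the generic point to $p$, because
$g(\xi+su)=P(s)\neq0$. The theorem now follows from Lemma~\ref{lem:divisor}.
\end{proof}

\begin{remark}\label{rem:cone}
The branch cubic of a smooth sextic double solid can be a cone over a smooth
plane cubic. The ramification divisor is then not unirational, and we do not
know whether $X$ is.
\end{remark}

\subsection{Double Veronese cones}

Let $\bbk$ be algebraically closed. A threefold $V_1$ has an equation
\[
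y^2+(a_1x+a_3)y+f=0,\qquad f=x^3+a_2x^2+a_4x+a_6,
\]
where $a_i$ is a form of degree $i$ in $t_0,t_1,t_2$. The role of the lines is
now played by parabolas. The resulting curves of fivefold contact are those
studied by C.~Salgado and R.~van Luijk \cite{SvL} on del Pezzo surfaces of
degree one.

\begin{prop}\label{prop:V1}
If $a_1$ is nonzero and does not divide $a_3$, then $V_1$ is unirational.
\end{prop}

\begin{proof}
Put $\xi=a_3/a_1$ and $\Phi=f(t,\xi)$. Then $\Phi$ has a pole of order $3$
along $a_1=0$, so it is not a square. Set $t_0=1$, and let a prime denote
$\partial/\partial t_1$. Exchanging $t_1$ and $t_2$ if necessary, we may
assume $\Phi'\ne0$. Put $\eta=\sqrt\Phi$. The point $p=(t_1,t_2,\xi,\eta)$ has
codimension $1$ in $V_1$, and its residue field $K=\bbk(t_1,t_2,\eta)$ is
unirational by Lemma~\ref{lem:frob}.

At $p$, the derivative of the equation with respect to $x$ is
$c=a_1\eta+\xi^2+a_4$. It is nonzero because $\eta\notin\bbk(t_1,t_2)$. The
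derivative with respect to $t_1$ is $\Phi'+c\xi'$. Put $\beta=\xi'+\Phi'/c$
and substitute
\[
(t_1,t_2,x,y)\mapsto(t_1+z,\ t_2,\ \xi+\beta z+x,\ \eta+y).
\]
The equation becomes
\[
y^2+(b_1x+b_3)y+x^3+b_2x^2+b_4x+b_6=0,
\]
where $b_i\in K[z]$ has degree at most $i$, and
\[
b_1(0)=a_1,\quad b_3=\gamma z+O(z^2),\quad b_4(0)=c,\quad
b_6=ez^2+O(z^3).
\]
Here $e\in K$ and $\gamma=a_1(\beta+\xi')=a_1\Phi'/c\neq0$.

Let $\calO=K[w]_{(w)}$ and $\theta=(1+\gamma w+ew^2)/c$. Setting $z=ws$ and
$x=\theta s^2$ gives an equation $y^2+P(s)y+F(s)=0$ of the shape considered in
Lemma~\ref{lem:residual}, with
\[
P_1=\gamma w,\qquad F_2=1+\gamma w,\qquad
P_2\equiv a_1/c,\quad F_3\equiv0\pmod w.
\]
The conditions of that lemma hold with $\lambda=1$. We obtain an $\calO$-point
of $V_1$ which reduces to $p$, and on which the original function $a_1x+a_3$
takes the nonzero value $P(s)$. Since $\calO$ is a local ring of $\bbP^1_K$,
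Lemma~\ref{lem:divisor} applies.
\end{proof}

\section{The other families}\label{sec:others}

In this section $\bbk$ is algebraically closed. The constructions that follow
are versions of classical ones, due to Fano, Enriques, Roth, Segre, Iskovskikh
and Takeuchi (see \cite{IP}). We give them in a form which can be checked in
characteristic $2$. For the quartic, Segre's construction leads to a conic
bundle over a rational surface, and Lemma~\ref{lem:frob} supplies the step
which is missing over $\bbC$.

We often enlarge the parameter space by marking points or a line on $X$. The
enlarged space will be irreducible and will dominate the original one. An open
condition which holds for one choice of equations and marked data then holds
for a general $X$ with suitable marked data. When we mark only points, it holds
for general points of $X$.

\subsection{Lines of high contact}

\begin{prop}\label{prop:contact}
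The general $V_2$, $X_4$, $X_6$ and $X_{10}$ are unirational.
\end{prop}

\begin{proof}
Let $(X,p)$ be a general pair, and take affine coordinates centered at $p$. In
each case we give a variety $E$ of directions $[u]$ and forms $A,B$ with
$\deg B=\deg A+1$, neither vanishing identically on $E$, such that
\[
\varphi([u])=\frac{A(u)}{B(u)}\,u
\]
defines a point of $X$. Let $C_p$ be the closure of $\varphi(E)$. Suppose that
$[u]\in E$ and $A(u)=0\ne B(u)$. Approaching $[u]$ along an arc in $E$ on which
$A\not\equiv0$, we see that $p\in C_p$ and $u\in T_pC_p$. The data will depend
algebraically on $p$. So by Lemma~\ref{lem:growth} it is enough to check that
these vectors $u$ span $T_pX$. Subscripts below denote homogeneous parts.

For $X_4$ the equation is $f_1+f_2+f_3+f_4=0$ with general $f_i$. Take the
smooth conic $E=V(f_1,f_2)$, with $A=f_3$ and $B=f_4$. Then $A$ has six distinct
zeros on $E$, none of them a zero of $B$. They span the plane of $E$, which is
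$\bbP(T_pX)$.

For $X_6$ the equations are $q_1+q_2=0$ and $c_1+c_2+c_3=0$. Take the smooth
conic $E=V(q_1,c_1,q_2)$, with $A=c_2$ and $B=c_3$. The four zeros of $A$ on $E$
span $\bbP(T_pX)$, and $B$ vanishes at none of them.

For $X_{10}$ write $X=W\cap V(q_1+q_2)$, where $W$ is the section of $\Gr(2,5)$
by two hyperplanes. The lines through $p$ in $\Gr(2,5)$ form the Segre variety
$\bbP^1\times\bbP^2\subset\bbP^5$. Those in $W$ form a general linear section of
codimension $2$, which is a twisted cubic $E\subset\bbP(T_pW)$. Take $A=q_1$ and
$B=q_2$. The three zeros of $A$ on $E$ span the plane $\bbP(T_pX)$, and $B$
vanishes at none of them.

For $V_2$ the equation is $y^2+gy+f=0$ with $\deg g=2$ and $\deg f=4$. Here we
use coordinates $u$ on $\bbP^3$, over which $X$ is \'etale at $p$. Let $h(u)$ be
the Taylor polynomial of degree $2$ of the function $y$ at $p$. Then
$h^2+gh+f=A+B$, where $A$ is a general cubic form and $B$ is a general quartic
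form. Take $E=\bbP^2$, and lift $\varphi$ to $X$ by setting $y=h$. The points of
the cubic curve $V(A)$ outside $V(B)$ span $\bbP^2=\bbP(T_pX)$.
\end{proof}

\subsection{Threefolds with a marked line}

Let $\Sigma$ be $\bbP^6$, $\mathrm{LGr}(3,6)$ or $G_2/P_2$, the ambient variety
of $X_8$, $X_{16}$ or $X_{18}$. The translates of the Schubert line in $\Sigma$
form a homogeneous space which is projective over $\bbZ$. Over $\bbC$ they
account for all lines in $\Sigma$ \cite{LM}, and each of our threefolds contains
a line \cite{Shok}. The locus of equations which vanish on some translate is
closed in the space of equations over $\bbZ$, and it contains the generic fiber.
So it is the whole space. Consequently, in characteristic $2$ a general
threefold in these three families is isomorphic to one cut out by general
equations vanishing on a fixed Schubert line $\Lambda$.

\begin{prop}\label{prop:line}
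The general $X_8$ is unirational. The general $X_{16}$ and $X_{18}$ are
rational.
\end{prop}

\begin{proof}
For $X_8$, choose coordinates $x_0,\dots,x_4,y_0,y_1$ with $\Lambda=\{x=0\}$.
The equations are
\[
y_0\,l_i(x)+y_1\,m_i(x)+r_i(x)=0,\qquad i=1,2,3,
\]
with $l_i,m_i$ linear and $r_i$ quadratic. For $t\in\bbP^2$ put
$l_t=\sum t_il_i$, define $m_t$ and $r_t$ likewise, and let
$\Gamma_t=V(l_t,m_t,r_t)\subset\bbP^4$. Let $Y$ be the variety of pairs $(t,x)$
such that $\Gamma_t$ is a smooth conic and $x\in\Gamma_t$. It is unirational by
Lemma~\ref{lem:frob}. If $(t,x)\in Y$ and the $3\times2$ matrix
$(l_i(x),m_i(x))$ has rank $2$, the three equations have a unique solution $y$.
This defines a rational map $Y\dashrightarrow X$.

To see that it is dominant, mark a further point of $X$ outside $\Lambda$. We
may take it to be $(x,y)=(e_0,0)$, which imposes only $r_i(e_0)=0$. For general
equations the matrix has rank $2$ at $e_0$; let $t$ be the relation among its
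rows. Then $l_t,m_t,r_t$ are general forms vanishing at $e_0$, so $\Gamma_t$ is
a smooth conic. The marked point is the image of $(t,e_0)$.

For $X_{16}$, the big cell of $\mathrm{LGr}(3,6)$ consists of the row spaces of
the matrices $(I\,|\,M)$, where $M=(m_{ij})$ is symmetric. It is embedded by
$(1,M,\adj M,\det M)$. Let $\Lambda$ consist of the subspaces
$\langle e_4,e_5,\alpha e_3+\beta e_6\rangle$. The linear forms vanishing on
$\Lambda$ are spanned by all the coordinates except $\det M$ and the cofactor
$m_{11}m_{22}+m_{12}^2$. Each of them is an affine linear function of
$(m_{11},m_{12},m_{22})$ over $\bbk[m_{13},m_{23},m_{33}]$. Three general such
equations have nonzero determinant, as the example $m_{11}=m_{12}=m_{22}=0$
shows. Solving them, we find that the irreducible threefold $X$ contains the
graph of a rational map $\bbA^3\dashrightarrow\bbA^3$. So $X$ is rational.

For $X_{18}$, realize $G_2/P_2\subset\Gr(2,7)$ as the variety of planes $U$ with
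$\psi(U,U,\cdot)=0$, where
\[
\psi=x_4\wedge(x_1\wedge x_7+x_2\wedge x_6+x_3\wedge x_5)
+x_1\wedge x_5\wedge x_6+x_2\wedge x_3\wedge x_7.
\]
In Pl\"ucker coordinates the conditions are
\begin{gather*}
p_{17}+p_{26}+p_{35}=0,\quad p_{14}=p_{23},\quad p_{15}=p_{24},\quad
p_{16}=p_{34},\\
p_{27}=p_{45},\quad p_{37}=p_{46},\quad p_{47}=p_{56}.
\end{gather*}
The big cell therefore consists of the row spaces of the matrices
\[
\begin{pmatrix}
1&0&b&c&d&z&c^2+bd\\
0&1&a&b&c&ac+b^2&z+ad+bc
\end{pmatrix}.
\]
Let $\Lambda$ consist of the planes $\langle\alpha e_5+\beta e_6,e_7\rangle$. The
linear forms vanishing on $\Lambda$ are spanned by the minors other than
$p_{57}$ and $p_{67}$. Each of these is an affine linear function of $(d,z)$
over $\bbk[a,b,c]$, and $p_{25}=d$, $p_{26}=z$ are among them. As before, two
general equations can be solved for $d$ and $z$, so $X$ is rational.
\end{proof}

\subsection{Threefolds defined by alternating forms}

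We begin with the remaining threefolds of index $2$.

\begin{lem}\label{lem:Vd}
Every $V_3$, $V_4$ and $V_5$ is unirational.
\end{lem}

\begin{proof}
For $V_3$ this is Koll\'ar's theorem. A threefold $V_4$ contains a line
\cite[Th\'eor\`eme~2.1]{DM}, and projection from the line is birational onto
$\bbP^3$ (see \cite[Theorem~A]{BW}).

A threefold $V_5$ consists of the planes in $\bbk^5$ which are isotropic for a
$3$-dimensional space $N$ of alternating forms. The hyperplane section of
$\Gr(2,5)$ defined by a form of rank $2$ is singular along a projective plane,
and this plane meets any two other hyperplanes. Since $V_5$ is smooth, all
nonzero forms in $N$ have rank $4$, and their kernels sweep out at most a
surface in $\bbP^4$. So for general $v$ the linear forms $\omega(v,\cdot)$,
$\omega\in N$, cut out a plane $U\ni v$, which is isotropic. The map
$\bbP^4\dashrightarrow V_5$, $v\mapsto U$, has fibers of dimension at most $1$.
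Hence it is dominant.
\end{proof}

\begin{prop}\label{prop:alt}
The general $X_{12}$, $X_{14}$ and $X_{22}$ are unirational.
\end{prop}

\begin{proof}
For $X_{12}$, let $V=\bbk^5$. The big cell of the spinor variety is
$\bigwedge^2V$, embedded by $M\mapsto(1,M,M^{(2)})$. Here
$M^{(2)}\in\bigwedge^4V\cong V^\vee$ is the vector of $4\times4$ Pfaffians. We
may assume that $X$ passes through $M=0$. Its equations are then
\[
\omega(M)+M^{(2)}(u)=0,\qquad(\omega,u)\in N,
\]
where $N$ is a general $7$-dimensional subspace of $\bigwedge^2V^\vee\oplus V$.
The points of $\bbP(N)$ with $\omega$ decomposable form a threefold $Y$ of type
$V_5$. We construct a dominant map $Y\dashrightarrow X$.

Let $\phi\in V^\vee$ be nonzero and put $H=\ker\phi$. For $M\in\bigwedge^2H$ we
have $M^{(2)}=\pi(M)\phi$, where $\pi$ is a quadratic form. Consider the
surjection
\[
r_\phi:\textstyle\bigwedge^2V^\vee\oplus V\to
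\bigl(\bigwedge^2H\oplus\bbk\bigr)^\vee,\qquad
r_\phi(\omega,u)(M,z)=\omega(M)+z\,\phi(u),
\]
onto a space of dimension $7$. Given $(\omega,u)\in Y$, suppose that
$\phi=\omega(u,\cdot)$ is nonzero. Then $\omega|_H=0$ and $\phi(u)=0$, so
$r_\phi|_N$ has rank at most $6$. Suppose further that the rank is $6$, and that
a generator $(M,z)$ of the annihilator of $r_\phi(N)$ has $\pi(M)\ne0$. Then
$zM/\pi(M)$ is a point of $X$. This defines a morphism on an open subset
$Y^\circ$ of $Y$.

Now mark a second general point $M\in X$. It has rank $4$. For $\phi=M^{(2)}$ we
have $M\in\bigwedge^2H$ and $\pi(M)=1$, and $N$ is a general $7$-dimensional
subspace of $r_\phi^{-1}((M,1)^\perp)$. Hence $r_\phi|_N$ has rank $6$, and its
kernel is spanned by a general element $(\phi\wedge\chi,u)$ of $\ker r_\phi$,
where $\chi\in V^\vee$ and $u\in H$. As
$(\phi\wedge\chi)(u,\cdot)=\chi(u)\phi\ne0$, this element lies in $Y^\circ$ and
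maps to $M$. So $Y^\circ$ is nonempty and dominates $X$.

The threefold $X_{14}$ consists of the planes in $V=\bbk^6$ isotropic for a
general $5$-dimensional space $N$ of alternating forms. The Pfaffian cubic is
singular exactly along the forms of rank $2$, which have codimension $6$ in
$\bbP^{14}$. By Bertini's theorem, the degenerate forms in $\bbP(N)$ make up a
smooth cubic threefold, and they all have rank $4$. The pairs $([\omega],[v])$
with $v\in\ker\omega$ form the projectivization $J$ of a vector bundle of rank
$2$ over this cubic, so $J$ is unirational.

For such a pair, the map $e_v:N\to V^\vee$, $\omega'\mapsto\omega'(v,\cdot)$, has
rank at most $4$. Where the rank is $4$, the annihilator of the image is an
isotropic plane containing $v$, that is, a point of $X$. Conversely, for a
general pair $(X,U)$ and general $v\in U$, the map $e_v:N\to(V/U)^\vee$ is onto.
If $\omega$ spans its kernel, then $([\omega],[v])\in J$ maps to $U$. So $J$
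dominates $X$.

Finally, let $X_{22}$ be defined by forms $\omega_1,\omega_2,\omega_3$ on
$V=\bbk^7$, and mark two points $U_0,U_1$. If $\dim(U_0\cap U_1)=2$, the line
joining them lies in $X$. Since $X$ is not a linear space, a general pair has
$\dim(U_0\cap U_1)\le1$. Over the set of such pairs in $\Gr(3,7)^2$, the triples
of forms vanishing on $U_0$ and $U_1$ make up a vector bundle. We may therefore
assume that $U_0\cap U_1=0$ and that the matrices $B_i$ of the pairings
$\omega_i:U_1\times U_0\to\bbk$ are general.

Consider the map $U\mapsto(U+U_0)/U_0$ from $X$ to the $\bbP^3$ of hyperplanes in
$V/U_0$. Its fiber through $U_1$ consists of the graphs of those linear maps
$T:U_1\to U_0$ for which the three matrices $B_iT$ are symmetric. For general
$B_i$ this forces $T=0$. Indeed, take for $B_1$ the identity, for $B_2$ a diagonal
matrix with distinct entries, and for $B_3$ the matrix of a $3$-cycle. The three
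conditions say in turn that $T$ is symmetric, diagonal and zero. So
$X\dashrightarrow\bbP^3$ is generically injective, hence dominant and purely
inseparable. By Lemma~\ref{lem:frob}, $X$ is unirational.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We follow Theorem~\ref{thm:list}. Projective space and the quadric are rational.
The other fifteen families with $\rho=1$ are covered by Theorem~\ref{thm:sds},
Proposition~\ref{prop:V1}, Lemma~\ref{lem:Vd} and
Propositions~\ref{prop:contact}, \ref{prop:line} and~\ref{prop:alt}.

Let $\rho\ge2$. If $X$ is a conic bundle over a rational surface, its generic
fiber is regular because $X$ is smooth. So $X$ is unirational by
Lemma~\ref{lem:frob}. Otherwise $X$ is birational to $\bbP^3$, to a quadric or to
some $V_d$. By Lemma~\ref{lem:Vd}, only the families 2-1 and 2-3 remain. Their
general members are birational to a general $V_1$ or $V_2$, which we have shown
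to be unirational.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
By Theorems~\ref{thm:main} and~\ref{thm:sds}, there is a dominant map
$\bbP^N\dashrightarrow X$ over $\overline F$. For a sextic double solid with $G$
smooth and $G(F)\ne\emptyset$, Theorem~\ref{thm:sds} gives such a map over the
perfect closure of $F$. In either case the map is defined over a finite
subextension $F'$. Since $F'$ is infinite, the images of the $F'$-points of
$\bbP^N$ are Zariski dense in $X$.
\end{proof}

\end{document}
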